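# Power-Law Relaxation in Critical Dynamics with a Conserved Order Parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the critical two-dimensional Ising model, we prove that spin-exchange dynamics relaxes in a time bounded by a power of the lattice size. This holds at every magnetization, for both local and global conservation. At zero magnetization, Kawasaki dynamics obeys $15/4\le z<\infty$. For global conservation, the exponent $z$ of the equilibrium auto-correlation, if it exists, is exactly that of model A.

---

Dynamic scaling rests on the assumption that the relaxation time of a critical system grows as a power $L^z$ of its size. The exponent $z$ is expected to depend on the conservation laws. Relaxation without conserved quantities is called model A, and relaxation with a conserved order parameter is called model B [1]. For model B, renormalization group methods predict $z=4-\eta$, which is $15/4$ for the two-dimensional Ising model.

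Zheng [2] examined this prediction by simulating a quench from a random state. For Kawasaki dynamics, which exchanges neighboring spins, the corrected estimate in that paper is $z=3.95(10)$. Other simulations support $15/4$ [3]. When arbitrarily distant spins are exchanged, Ref. [2] finds $z=2.325(10)$ and an auto-correlation exponent $\lambda=0.677(8)$, and regards both as different from those of model A, where $z=2.1665(12)$ [4]. Whether a global conservation law can change $z$ had already been debated on numerical and heuristic grounds [5].

Much less has been proved. For model A, Lubetzky and Sly [6] established a power-law upper bound at the critical point. Their argument uses monotonicity and the Markov property, and both are lost when the magnetization is fixed. For Kawasaki dynamics, the relaxation time is of order $L^2$ under strong mixing conditions [7], which fail at criticality. The more recent criteria of Ref. [8] also leave the critical point open. To our knowledge, the best upper bound there is $e^{CL}$, which holds at every temperature and is attained in the coexistence region [9]. Thus even the finiteness of $z$ was unproved.

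In this letter we replace $e^{CL}$ by a power of $L$, for both updating schemes of Ref. [2]. We then compare the globally conserved dynamics with model A.

Let $\Lambda$ be the $L\times L$ torus, with spins $\sigma_x=\pm1$ and reduced energy
$$H=-K\sum_{\langle xy\rangle}\sigma_x\sigma_y,\qquad K=\tfrac12\ln(1+\sqrt2).$$
Fix a positive function $\phi$ with $\phi(u)=e^{-u}\phi(-u)$. The heat-bath and Metropolis algorithms are examples. In the *local* (Kawasaki) dynamics, each neighboring pair exchanges its spins at rate $\phi(\Delta H)$. In the *global* dynamics, every pair does so at rate $L^{-2}\phi(\Delta H)$. The number $k$ of plus spins is conserved. We denote the inverse spectral gaps by $T_{\rm loc}$ and $T_{\rm glob}$.

**Theorem 1.** *There are constants $c,C>0$ and $z_*<\infty$ such that, for all $L\ge3$ and all $0<k<L^2$,*
$$T_{\rm loc},\ T_{\rm glob}\le CL^{z_*}.\tag{1}$$
*The same bound holds in an $L\times L$ square with arbitrary frozen boundary spins. On the torus with $L$ even and $k=L^2/2$,*
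$$T_{\rm loc}\ge cL^{15/4},\qquad T_{\rm glob}\ge cL^{7/4}.\tag{2}$$

Every configuration has probability at least $e^{-CL^2}$. Hence (1) also bounds the mixing time from the worst initial state by $CL^{z_*+2}$.

As in Ref. [6], we cut the system repeatedly and lose a constant factor per cut. As in Ref. [7], we treat the constraint by local limit estimates. The main point is that freezing a line of spins shifts the magnetization by only a bounded number of standard deviations. We need this through the whole crossover in a magnetic field, because a piece of the system can have any magnetization.

Let $N_V$ be the number of plus spins in $V$. With spins $\tau$ frozen outside $V$, define
$$\mu^\tau_{V,h}\propto e^{-H+hN_V},\qquad \nu^\tau_{V,k}=\mu^\tau_{V,h}(\,\cdot\mid N_V=k).$$
The canonical measure $\nu$ does not depend on $h$. Under $\mu$, the odds for a spin to be plus, given any other spins, lie between $e^{h-8K}$ and $e^{h+8K}$. Distances are taken in the maximum norm, and $B_r=\{x:|x|<r\}$. Constants $c,C$ never depend on sizes, fields or boundary spins.

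Besides the FKG and Griffiths inequalities and the random-cluster representation, we use the following results.

**(a)** In the critical random-cluster model with cluster weight 2, crossing probabilities of rectangles of bounded aspect ratio stay away from 0 and 1, uniformly in the boundary condition [10]. Consequently, an annulus of radii $r$ and $3r$ has no open radial crossing with probability at least $c$.

**(b)** The critical Gibbs measure $\mu_\infty$ on $\mathbb Z^2$ is unique, and $\langle\sigma_0\sigma_x\rangle\ge c|x|^{-1/4}$ for $x\neq0$. With plus boundary spins, $\langle\sigma_0\rangle^+_{B_r}\le Cr^{-1/8}$ [10, 11].

**(c)** For a ferromagnet on a finite graph, freeze a set of spins to all plus or to all minus. The resulting difference $\langle\sigma_o\rangle^+-\langle\sigma_o\rangle^-$, with arbitrary site-dependent fields, is at most its value in zero field. This is the Ding–Song–Sun inequality [12].

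**(d)** Give the state space of a finite reversible chain a connected graph structure. If one step from any two adjacent states can be coupled with expected distance at most $1-\alpha$, then the spectral gap is at least $\alpha$. This is path coupling [13].

We first show that separated sets are independent up to a constant factor, in any field. Related mixing estimates appear in Refs. [6, 14].

**Lemma 1.** *Let $\mu$ be the critical Ising measure on a finite subgraph of $\mathbb Z^2$ or of the torus, with arbitrary site-dependent fields. Let $S,S'$ be disjoint, with $\operatorname{diam}S\le10\operatorname{dist}(S,S')$. For all configurations $\omega$ on $S$ and $\omega'$ on $S'$,*
$$c\,\mu(\omega)\mu(\omega')\le\mu(\omega,\omega')\le C\mu(\omega)\mu(\omega').$$

*Proof.* It suffices to bound
$$G(\omega,\omega')=\ln\frac{\mu(\omega,\omega')\mu(-,-)}{\mu(\omega,-)\mu(-,\omega')}.$$
The ratio $\mu(\omega,\omega')/\mu(\omega,-)$ is a product of conditional odds of single spins, each increasing in $\omega$ by FKG. So $G$ increases in $\omega$, and likewise in $\omega'$. Thus $0\le G\le G(+,+)=:4J$.

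Contract $S$ and $S'$ to vertices $o$ and $o'$. Their joint law is proportional to $\exp(J\sigma_o\sigma_{o'}+a\sigma_o+a'\sigma_{o'})$ for some $a,a'$. Add the field $-a$ at $o$ and apply (c), freezing $o'$. This bounds $\tanh J$ by the zero-field correlation of $o$ and $o'$. That correlation is the probability that the two wired sets are connected in the random-cluster model. Adding lattice edges only increases it, so we may assume that the annuli used below are present.

Let $d=\operatorname{dist}(S,S')$. If $d<10$, all edges leaving $S$ are closed with probability at least $c$. Otherwise put $r=\lfloor d/10\rfloor$. Cover the sites at distance $\lfloor d/2\rfloor$ from $S$ by a bounded number of squares of radius $r$ centered at such sites. The surrounding annuli of outer radius $3r$ avoid $S\cup S'$, and a path from $S$ to $S'$ must cross one of them. By (a) and FKG, none is crossed with probability at least $c$. Hence $\tanh J\le1-c$. ∎

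Next we consider the influence of the boundary on one spin,
$$\delta_h(r)=\mu^+_{B_r,h}(\sigma_0=+)-\mu^-_{B_r,h}(\sigma_0=+).$$
It is even in $h$ and, by FKG, non-increasing in $r$.

**Lemma 2.** *For $r\ge1$,*
$$\delta_h(r)\le C\min\{r^{-1/8},\ e^{-|h|},\ |h|^{-1}r^{-2}\}.$$

*Proof.* The first bound follows from (b) and (c), and the second from the bound on the odds. For the third we need a form of the Lebowitz inequality. For site-dependent fields $g,b\ge0$,
$$\operatorname{Cov}_{g+b}(\sigma_x,\sigma_y)\le\operatorname{Cov}_{g-b}(\sigma_x,\sigma_y).\tag{3}$$

We recall the argument of Ellis and Monroe [15]. Take independent copies $\sigma^1,\sigma^2$ in the field $g+b$ and $\sigma^3,\sigma^4$ in the field $g-b$. Let $\alpha_1,\dots,\alpha_4$ be their half-sums with signs $(++++)$, $(++--)$, $(+-+-)$ and $(-++-)$. This transformation is orthogonal, so the interaction stays ferromagnetic, and the field term becomes $2g\alpha_1+2b\alpha_2$. By symmetry, the single-site sum of a monomial vanishes unless its four exponents have equal parity. In that case it is nonnegative, because $\alpha_1\alpha_2=\alpha_3\alpha_4$. Expanding the Boltzmann factor shows that all moments are nonnegative. The right side of (3) minus the left side equals $\langle\alpha_{3,x}\alpha_{4,y}+\alpha_{4,x}\alpha_{3,y}\rangle$, which proves (3).

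Now let $h>0$. We integrate over a field, in the spirit of Aizenman and Wehr [16]. Put the field $h$ on $B_{2r}\setminus B_r$ and the field $u\in[0,h]$ on $B_r$. Let $I(u)=E_u^+N_{B_r}-E_u^-N_{B_r}$, where $\pm$ refers to the boundary of $B_{2r}$. By (3), $I$ is non-increasing. Therefore
$$hI(h)\le\int_0^hI(u)\,du=\ln\frac{E_0^+e^{hN_{B_r}}}{E_0^-e^{hN_{B_r}}}\le C.$$
The last step is Lemma 1, applied to $B_r$ and the outer boundary of $B_{2r}$. By FKG, $I(h)\ge|B_r|\,\delta_h(3r)$. Monotonicity in $r$ gives the third bound for $r\ge3$. For $r<3$ it follows from the second. ∎

A *box* is a product of two arcs of the torus, where an arc may be a whole circle. At length scale $\ell$, define
$$\xi=\min\{\ell,\max(1,|h|^{-8/15})\},\qquad s=\ell\,\xi^{7/8}e^{-|h|/2}.$$
Note that $s\le\ell^{15/8}$, with equality at $h=0$. The next lemma shows that $s$ controls both the fluctuations of $N$ and the effect of the boundary.

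**Lemma 3.** *Let $Q\ne\Lambda$ be a box with sides in $[\ell/4,\ell]$. For all $h,\tau,\tau'$ and $|q|\le\pi$,*
$$|E^\tau N_Q-E^{\tau'}N_Q|\le Cs,\qquad \operatorname{Var}^\tau N_Q\le Cs^2,\tag{4}$$
$$|E^\tau e^{iqN_Q}|\le\exp\big(-c\min\{|sq|^2,|sq|^{16/15}\}\big).\tag{5}$$
*In particular, by Fourier inversion, $\mu^\tau_{Q,h}(N_Q=j)\le C/s$ for every $j$.*

*Proof.* Write $\delta=\delta_h$ and $D=\sum_{r=1}^\ell\delta(r)$. Lemma 2 gives $D\le Cs/\ell$. To see this, split the sum at $\xi$ if $|h|\le1$, and at $e^{|h|/2}$ otherwise.

Let $d_x$ be the distance from $x$ to the complement of $Q$. Each value of $d_x$ occurs at most $4\ell$ times. So the difference of the means is at most $\sum_x\delta(d_x)\le4\ell D$.

Pairs with $|x-y|\le1$ contribute at most $C\ell^2e^{-|h|}$ to the variance. For any other pair, let $\rho=\lfloor|x-y|/2\rfloor$. Condition on the spins outside $x+B_{\min(d_x,\rho)}$ and $y+B_{\min(d_y,\rho)}$. The two squares become independent, so
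$$\operatorname{Cov}(N_{\{x\}},N_{\{y\}})\le[\delta(d_x)+\delta(\rho)]\,[\delta(d_y)+\delta(\rho)].$$
For fixed $x$ we have $\sum_y\delta(\rho)\le C\ell D$. Since $r\delta(r)\le D$, we also have $\sum_y\delta(\rho)^2\le CD^2$. The sum over all these pairs is thus at most $C\ell^2D^2$, which proves (4).

For (5), first consider a square $R$ of side $r$. By (4), $\operatorname{Var}N_R\le Cr^{15/4}$ in every field. Integrating twice in the field gives
$$Ee^{u(N_R-EN_R)}\le e^{Cu^2r^{15/4}}.$$
The third and fourth absolute central moments are therefore at most $Cr^{45/8}$ and $Cr^{15/2}$.

Let $R'$ be the central square of side $\lceil r/3\rceil$. By FKG, $\operatorname{Var}N_R\ge\operatorname{Var}N_{R'}$. At $h=0$, Lemma 1 shows that the law of the spins in $R'$ is within a constant factor of their law under $\mu_\infty$. Hence (b) gives $\operatorname{Var}N_R\ge cr^{15/4}$ for all boundary spins. The $h$-derivative of the variance is the third central moment, so this bound persists for $|h|\le c_0r^{-15/8}$, with $c_0$ small.

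Apply $\cos v\le1-v^2/2+v^4/24$ to the difference of two independent copies of $qN_R$. After decreasing $c_0$, we obtain
$$|Ee^{iqN_R}|\le\exp(-ce^{-|h|}q^2r^{15/4})\qquad\text{for }|h|,|q|\le c_0r^{-15/8}.\tag{6}$$
For $r=1$, the same bound holds for all $h$ and $|q|\le\pi$, by the bound on the odds.

Choose $r=\max\{1,\lfloor c_1\min(\xi,|q|^{-8/15})\rfloor\}$, with $c_1$ small enough for (6) to apply. The box $Q$ contains $c(\ell/r)^2$ non-adjacent squares of side $r$. They are independent given the other spins, so
$$|Ee^{iqN_Q}|\le\exp(-ce^{-|h|}\ell^2q^2r^{7/4}).$$
If $|h|>1$ or $\xi\le|q|^{-8/15}$, the right side is at most $\exp(-cs^2q^2)$. Otherwise it is at most $\exp(-c\ell^2|q|^{16/15})$, and $\ell^2\ge s^{16/15}$. ∎

Camia, Garban and Newman [17] found the exponent $16/15$ for the continuum magnetization and deduced that its density is analytic. We use their observation to obtain a uniform lower bound on the lattice.

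**Lemma 4.** *Let $W$ be a union of two to four mutually non-adjacent boxes with sides in $[\ell/4,\ell]$. For every $M$ there are $s_M,c_M>0$ such that*
$$\mu^\tau_{W,h}(N_W=j)\ge c_M/s$$
*whenever $s\ge s_M$ and the integer $j$ satisfies $|j-EN_W|\le Ms$.*

*Proof.* Otherwise there is a sequence of examples with $s\to\infty$ and $s\,\mu(N_W=j)\to0$. Write $N_W=X+Y$, where $X$ counts the plus spins in one box. Then $X$ and $Y$ are independent. By (4), along a subsequence, $(X-EX)/s$ and $(Y-EY)/s$ converge in law and $(j-EN_W)/s$ tends to some $v$.

The limiting characteristic functions inherit the decay (5). Since $16/15>1$, the limits have real-analytic densities $p_1,p_2$, each positive outside a discrete set. Fourier inversion and dominated convergence give
$$s\,\mu(N_W=j)\to\int p_1(w)\,p_2(v-w)\,dw>0,$$
which is a contradiction. ∎

We now describe the cuts. Call $V$ *admissible at scale $\ell$* if it is one box or a union of two non-adjacent boxes, its longest side is $\ell$, and all its sides are at least $\ell/4$. Choose a side of length $\ell$ and number the cross-sections of that box along it. Let $S$ and $S'$ be the cross-sections numbered $\lfloor\ell/3\rfloor$ and $\lfloor2\ell/3\rfloor$. For $\ell\ge24$, Lemma 1 applies to $S,S'$, and Lemma 4 applies to $W=V\setminus(S\cup S')$.

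Write $\sigma^{xy}$ for $\sigma$ with the spins at $x$ and $y$ exchanged. For any set $V$, let $\gamma(V)$ be the least constant such that
$$\operatorname{Var}_\nu f\le\gamma(V)\sum_{\{x,y\}\subset V}E_\nu\big[(f(\sigma^{xy})-f(\sigma))^2\big]\tag{7}$$
for all $f$ and all $\nu=\nu^\tau_{V,k}$.

**Lemma 5.** *There is an $\ell_0$ such that every $V$ admissible at a scale $\ell\ge\ell_0$ satisfies*
$$\gamma(V)\le C\max\{1,\gamma(V\setminus S),\gamma(V\setminus S')\}.$$

*Proof.* First let $1\le k\le\epsilon|V|$, with $\epsilon$ a small constant. Consider the reversible chain that removes a uniformly chosen plus spin and reinserts it at a minus site, chosen according to the Boltzmann weight.

Couple two states that differ in the position of one plus spin. With probability $1/k$ that spin is removed, and the states merge. Otherwise we remove the same spin in both. The insertion weights lie in $[e^{-8K},e^{8K}]$ on the available sites and differ at no more than ten sites. So the insertions can be made to agree except with probability $C_1/|V|$, and a disagreement adds at most one to the distance. The expected distance is at most
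$$1-\frac1k+\frac{C_1}{|V|}\le1-\frac1{2k}.$$
Each exchange has transition probability at most $C/(k|V|)$. By (d), inequality (7) holds with constant $C/|V|$. The case $k\ge(1-\epsilon)|V|$ is symmetric.

For the remaining $k$, choose $h$ such that $EN_V=k$ under $\mu=\mu^\tau_{V,h}$. Then $|h|\le8K+\ln(1/\epsilon)$, so $s\ge c\ell$. As the configurations $\omega,\omega'$ on $S,S'$ vary, (4) shows that $E[N_V\mid\omega,\omega']$ changes by at most $2\ell+Cs$. Its average is $k$, so it always lies within $Cs$ of $k$. Lemmas 3 and 4 give
$$c/s\le\mu(N_V=k\mid\omega,\omega')\le C/s\qquad\text{for all }\omega,\omega'.\tag{8}$$
Thus the joint law of $(\omega,\omega')$ under $\nu$ is within a constant factor of its law under $\mu$. By Lemma 1,
$$\nu(\omega,\omega')\ge c\,\nu(\omega)\nu(\omega').$$

The joint law is therefore a mixture of the product law, with weight $c$, and another law with the same marginals. So a function of $\omega$ and a function of $\omega'$ have correlation coefficient at most $1-c$.

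Let $f$ have mean zero, and let $F,F'$ be its conditional expectations given $\omega$ and given $\omega'$. In $L^2(\nu)$,
$$\|F\|^2+\|F'\|^2=\langle f,F+F'\rangle\le\|f\|\sqrt{(2-c)(\|F\|^2+\|F'\|^2)}.$$
Hence $\|F\|^2+\|F'\|^2\le(2-c)\|f\|^2$, that is,
$$c\operatorname{Var}_\nu f\le E_\nu\operatorname{Var}(f\mid\omega)+E_\nu\operatorname{Var}(f\mid\omega').$$
The conditional measures are canonical measures on $V\setminus S$ and $V\setminus S'$. Applying (7) to them proves the lemma. ∎

Each cut may add a box. We must keep their number bounded, since the boundary shifts of many boxes would outgrow the fluctuations.

**Lemma 6.** *Let $V$ be a union of three mutually non-adjacent boxes $Q_1,Q_2,Q_3$, each of aspect ratio at most 4. Then $\gamma(V)\le C\max_i\gamma(V\setminus Q_i)$.*

*Proof.* Consider one of the boxes, $Q$, with longest side $\ell$, and put $Z(j)=\mu^\tau_{Q,0}(N_Q=j)$. We claim that for each $0\le k\le|Q|$ there is an $h$ with
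$$Z(k)e^{hk}\ge c\max_jZ(j)e^{hj}.\tag{9}$$

Suppose that $\min(k,|Q|-k)\ge k_0$, with $k_0$ a large constant. Choose $h$ with $EN_Q=k$. The bound on the odds gives $s^2\ge\ell^2e^{-|h|}\ge ck_0$. Condition on the two cross-sections of $Q$. By (4) and Chebyshev's inequality, the conditional mean of $N_Q$ lies within $Cs$ of $k$ with probability at least $1/2$. Lemma 4 then gives $\mu(N_Q=k)\ge c/s$, and Lemma 3 gives (9).

If $k<k_0$, take $e^h=1/|Q|$. The ratio $Z(j)/Z(0)$ is within a factor $e^{8Kj}$ of $\binom{|Q|}{j}$. So $Z(j)e^{hj}/Z(0)$ is at most $e^{8Kj}/j!\le C$ for all $j$, and at least $c$ for $j=k$. The case $|Q|-k<k_0$ is symmetric, and the claim follows.

Now define
$$\tilde Z(k)=\inf_h\max_jZ(j)e^{h(j-k)}.$$
This sequence is log-concave, and $Z\le\tilde Z\le CZ$ by (9). Write $n_i=N_{Q_i}$ and reweight $\nu$ by $\prod_i\tilde Z_i(n_i)/Z_i(n_i)$. Variances and mean conditional variances change by bounded factors, so we may work with the new measure. Under it, $n=(n_1,n_2,n_3)$ consists of independent log-concave variables conditioned on their sum. Given $n$, the boxes are independent.

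Consider the chain on $n$ that keeps a uniformly chosen coordinate and resamples the other two. By log-concavity, each resampled coordinate increases stochastically with the sum of the two. This is Efron's monotonicity [18], and follows here by comparing likelihood ratios. Hence, when the sum grows by one, the quantile coupling raises exactly one coordinate by one.

Take two states that differ by the transfer of one unit. They merge if the two affected coordinates are resampled, and stay at distance one otherwise. By (d) the gap is at least $1/3$, which means that
$$\operatorname{Var}g\le\sum_iE\operatorname{Var}(g\mid n_i)\qquad\text{for all }g=g(n).$$

Take $g=E[f\mid n]$ and put $v_i=E\operatorname{Var}(f\mid\sigma_{Q_i})$. Given $n_i$, the spins in $Q_i$ are independent of the other boxes. Therefore
$$g-E[g\mid n_i]=E\big[f-E[f\mid\sigma_{Q_i}]\,\big|\,n\big],$$
and Jensen's inequality gives $\operatorname{Var}g\le\sum_iv_i$.

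Tensorization of the variance bounds $E\operatorname{Var}(f\mid n)$ by the sum of the three mean variances in which only one box varies. The term in which $Q_j$ varies is at most $v_i$ for any $i\ne j$. Altogether $\operatorname{Var}f\le2\sum_iv_i$. Returning to $\nu$ and applying (7) on each $V\setminus Q_i$ proves the lemma. ∎

*Proof of Theorem 1.* Let $V$ be admissible at a scale $\ell\ge\ell_0$. By Lemmas 5 and 6, $\gamma(V)\le C\max\{1,\gamma(V')\}$, where $V'$ is obtained by cutting a longest side and, if three boxes result, dropping one. The set $V'$ is again admissible.

Two steps turn the torus into a square. From then on, six steps reduce the scale from $\ell$ to at most $3\ell/4$, unless it falls below $\ell_0$ first. Indeed, give a box the weight 0, 1 or 3 according as it has zero, one or two sides longer than $3\ell/4$. The total weight is at most 6, and each step lowers it while it is positive. Below the scale $\ell_0$ there are only finitely many chains, all irreducible, so $\gamma\le C$. Hence
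$$\gamma(\Lambda)\le C^{O(\ln L)}=L^{O(1)},$$
and $T_{\rm glob}\le CL^2\gamma(\Lambda)$. A square with frozen boundary is an admissible subset of a larger torus, so it is covered too.

For the local dynamics, we exchange a plus spin at $x$ with a minus spin at $y$ along a shortest lattice path. Put $y_0=x$, and let $y_1,\dots,y_m=y$ be the successive minus sites of $\sigma$ on the path. For $i=1,\dots,m$, move the minus spin at $y_i$ back to $y_{i-1}$ by neighboring exchanges. This produces $\sigma^{xy}$ in at most $2L$ steps.

Every intermediate state differs from $\sigma$ at no more than four sites. So it has a comparable probability, and it arises from at most $CL^{12}$ triples $(\sigma,x,y)$. The Cauchy–Schwarz inequality gives $T_{\rm loc}\le CL^{13}\gamma(\Lambda)$. This proves (1).

For (2) we use a slowly varying test function, as in the classical variational argument [19]. What has to be shown is that the constraint does not suppress its variance. We may assume that $L$ is large. Take squares $Q_1,Q_2$ of side $\lceil L/4\rceil$ at distance at least $L/5$. Let $\psi:\Lambda\to[0,1]$ equal 1 on $Q_1$ and 0 on $Q_2$, with increments at most $C/L$. Put $f=\sum_x\psi(x)N_{\{x\}}$.

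Here $h=0$ and $s=L^{15/8}$. Given the spins outside the squares, the values of $f$ and $N_\Lambda$ determine the independent variables $N_{Q_1}$ and $N_{Q_2}$. By Lemma 3 and (8), for every real $a$,
$$\nu(|f-a|\le\kappa s)\le\frac{(2\kappa s+1)(C/s)^2}{c/s}\le\frac12$$
if the constant $\kappa$ is small. Thus $\operatorname{Var}_\nu f\ge cL^{15/4}$. The Dirichlet form of $f$ is at most $C$ for the local dynamics and at most $CL^2$ for the global one. This proves (2). ∎

We turn to the observables measured in Ref. [2], the auto-correlation and the spatial correlation,
$$A(t)=\lim_{L\to\infty}\langle\sigma_0(0)\sigma_0(t)\rangle,\qquad C(x,t)=\lim_{L\to\infty}\langle\sigma_0(t)\sigma_x(t)\rangle.$$
We compare the global dynamics at zero magnetization with model A. The latter flips the spin at $x$ at rate $\phi(\Delta_x)$, where $\Delta_x$ is the energy change of the flip.

**Theorem 2.** *(i) Start both dynamics in equilibrium. For any $\phi$ there are $c,C>0$ such that $\hat A(p)=\int_0^\infty e^{-pt}A(t)\,dt$ satisfies*
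$$c\,\hat A_{\rm A}(p)\le\hat A_{\rm glob}(p)\le C\hat A_{\rm A}(p)\qquad\text{for all }p>0.$$

*(ii) Start both from a uniformly random state, and let $\phi(u)=e^{-u/2}$. There is a deterministic function $\theta$, with $ct\le\theta(t)\le Ct$, such that*
$$C_{\rm glob}(x,t)=C_{\rm A}(x,\theta(t)),\qquad A_{\rm glob}(t)=A_{\rm A}(\theta(t)).$$

In equilibrium, the scaling law $A(t)\sim t^{-\eta/z}$ gives $\hat A(p)=p^{-1+\eta/z+o(1)}$ as $p\to0$. By (i), if either dynamics has this behavior, then so does the other, with the same $z$. This covers the heat-bath and Metropolis algorithms. For the rate in (ii), the quench exponents $z$ and $\lambda$ agree as well, whenever they exist.

*Proof.* Let $\nabla_xF$ be the change of $F$ under a flip at $x$. Suppose $F$ is obtained by evolving a local function for a bounded time under a spin-flip dynamics with bounded finite-range rates. The finite speed of propagation [20] gives $\|\nabla_xF\|_\infty\le Ce^{-|x|}$, uniformly in $L$, where $C$ depends on the function and the time bound. It follows that $\sum_{x,y}\|\nabla_x\nabla_yF\|_\infty\le C$.

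Exchanging two opposite, non-adjacent spins costs $\Delta_x+\Delta_y$. So the generator of the global dynamics satisfies
$$\mathcal LF=\sum_xw_x\nabla_xF+O(L^{-2}),\qquad w_x=\frac1{L^2}\sum_y\mathbf 1(\sigma_y=-\sigma_x)\,\phi(\Delta_x+\Delta_y).\tag{10}$$

For (i), we first show that the spatial average of a local function converges in $\nu$-probability to its $\mu_\infty$-mean. Under the unconstrained measure, condition on a grid of large fixed mesh. By uniqueness, the conditional mean of the average is uniformly close to the $\mu_\infty$-mean. The cells are independent, so Hoeffding's inequality bounds the probability of a fixed deviation by $e^{-cL^2}$. By (8), imposing the constraint costs only a factor $CL^{15/8}$. This proves the convergence. By translation invariance, $\nu$ also converges locally to $\mu_\infty$.

Thus $\max_x|w_x-\bar w_x|\to0$ in $L^1(\nu)$, where
$$\bar w_x(\sigma)=\int\mathbf 1(\sigma'_0=-\sigma_x)\,\phi\big(\Delta_x(\sigma)+\Delta_0(\sigma')\big)\,d\mu_\infty(\sigma').$$
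Let $\bar{\mathcal L}$ be the spin-flip generator with rates $\bar w_x$, and put $F_t=e^{t\bar{\mathcal L}}\sigma_0$. By Duhamel's formula, stationarity and (10),
$$\|e^{t\mathcal L}\sigma_0-F_t\|_{L^1(\nu)}\le\int_0^t\|(\mathcal L-\bar{\mathcal L})F_u\|_{L^1(\nu)}\,du\to0.$$
So $A_{\rm glob}$ exists and is the auto-correlation of this spin-flip dynamics under $\mu_\infty$.

Flip $\sigma'_0$ in the integral defining $\bar w_x$ and use $\phi(u)=e^{-u}\phi(-u)$. This shows that flipping $\sigma_x$ multiplies $\bar w_x$ by $e^{\Delta_x(\sigma)}$, which is detailed balance. The rates are bounded above and below. Hence their Dirichlet form $\mathcal E$ is within constant factors of that of model A. Part (i) follows from the variational formula
$$\hat A(p)=\sup_{f\ \rm local}\{2\mu_\infty(f\sigma_0)-p\,\mu_\infty(f^2)-\mathcal E(f)\}.$$

For (ii), the rates factorize as $w_x=e^{-\Delta_x/2}a_{-\sigma_x}$, where $a_\pm$ is the spatial average of $f_\pm=\mathbf 1(\sigma_0=\pm)e^{-\Delta_0/2}$. Let $m_f(t)$ be the expectation of a local function $f$ in infinite-volume model A. By symmetry $m_{f_+}=m_{f_-}$, and this smooth function lies between two positive constants. Define $\theta$ by $\theta'=m_{f_+}(\theta)$ and $\theta(0)=0$. Put
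$$\varepsilon(u)=\sum_\pm E\,|a_\pm(\sigma(u))-\theta'(u)|.$$

Let $P$ be the semigroup of model A on the torus. For $u\le t$, let $U_u$ be the spatial average of $P_{\theta(t)-\theta(u)}f$. By (10), the drift of $U_u(\sigma(u))$ under the global dynamics has mean absolute value at most $C\varepsilon(u)+O(L^{-2})$. Its jumps have size $O(L^{-2})$ and total rate $O(L^2)$, so its martingale part has variance $O(L^{-2})$. By the law of large numbers for the initial state, $U_0(\sigma(0))\to m_f(\theta(t))$ in probability. Therefore, uniformly for bounded $t$,
$$E\,|U_t(\sigma(t))-m_f(\theta(t))|\le o(1)+C\int_0^t\varepsilon(u)\,du.$$

Taking $f=f_\pm$ and applying Gronwall's inequality gives $\varepsilon\to0$. Taking $f=\sigma_0\sigma_x$ then gives the identity for $C(x,t)$. For $A(t)$, carry the initial spins along as frozen variables and take $f=\sigma_0(0)\sigma_0$. ∎

In conclusion, critical slowing down in the two-dimensional Ising model with a conserved order parameter is at most a power law, at every magnetization. At zero magnetization it is also at least a power law, and for Kawasaki dynamics every limit point of $\ln T_{\rm loc}/\ln L$ lies in $[15/4,z_*]$. The constant $z_*$ is not explicit, and the equality $z=15/4$ remains open.

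Global conservation does not change the equilibrium exponent of model A. For the rate $e^{-\Delta H/2}$, it does not change the quench exponents either. We have not proved that the finite-size, equilibrium and quench definitions of $z$ agree. If they do, as dynamic scaling asserts, then the difference between $2.325(10)$ and $2.1665(12)$ cannot persist asymptotically.
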